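\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}
\usepackage[margin=32mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\hat}{\widehat}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}

\begin{document}
\title[Pinned distance sets below dimension $5/4$]{Weighted restriction for most radii and pinned distance sets below dimension $5/4$}
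\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted $L^2$ estimate for the Fourier extension operators of circles which, on average over the radius, gains a power over the bound given by refined decoupling. As an application, we show that there is an absolute constant $c>0$ such that every compact planar set of Hausdorff dimension greater than $5/4-c$ has a pinned distance set of positive Lebesgue measure. This lowers the threshold $5/4$ of Guth, Iosevich, Ou and Wang.
\end{abstract}

\maketitle

\section{Introduction}
For $r>0$ and $f\in L^2(\S^1)$, let
\[ E_rf(y)=\int_{\S^1}f(\om)e^{iry\cdot\om}\,d\om,\qquad y\in\R^2. \]
We study the size of $E_rf$ on a fractal measure when a few directions may be discarded at each point. An estimate of this kind, based on refined decoupling, is the core of the work of Guth, Iosevich, Ou and Wang \cite{GIOW} on pinned distances. Related weighted estimates were developed in \cite{DZ,DORZ,Kim}. All of these treat one radius at a time. We show that the bound of \cite{GIOW} can be nearly attained only for a sparse set of radii.

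To state the result, let $R$ be large and partition $\S^1$ into arcs $\theta$ of length $\sim R^{-1/2}$. Let $\{\chi_\theta\}$ be a smooth partition of unity with $\chi_\theta$ adapted to $2\theta$. A \emph{pruning} is a Borel function $\beta(y,\theta)$ with values in $[0,1]$. Given a pruning and a measure $\nu$, define
\[ E_r^\beta f(y)=\sum_\theta\beta(y,\theta)E_r(\chi_\theta f)(y),\qquad
\cN_r(\beta,\nu)=\sup_{\|f\|_2=1}\int|E_r^\beta f|^2\,d\nu. \]
Our main estimate is the following.

\begin{theorem}\label{thm:main}
There is $c_0>0$ such that the following holds for all large $R$. Let $\nu$ be a probability measure on $B(0,1/2)$ and let $\la$ be a measure on $[R/2,2R]$. Suppose that
\begin{align}
\nu(B(y,\rho))&\le R^{c_0}\rho^{5/4}&&\text{for all $y$ and all }\rho\ge R^{-1},\label{eqn:nu}\\
\la(I)&\le(|I|/R)^{1/4}&&\text{for all intervals $I$ with }|I|\ge1.\label{eqn:la}
\end{align}
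Then there is a pruning $\beta$ such that
\begin{equation}\label{eqn:main}
R^{-\frac12}\sum_\theta\int(1-\beta(y,\theta))\,d\nu(y)\le R^{-c_0},\qquad
\int\cN_r(\beta,\nu)\,d\la(r)\le R^{-\frac34-c_0}.
\end{equation}
\end{theorem}

\begin{remark}
For a $5/4$-dimensional measure, the argument of \cite{GIOW} gives a pruning with $\cN_r\le C_\epsilon R^{-3/4+\epsilon}$ for every $r$. That argument applies equally to the parabola, where it cannot be improved; see Section \ref{sec:example}.
\end{remark}

\begin{remark}
The pruning does not depend on $r$, and $\la$ may be very singular. Both features are needed in the application, where $\la$ is the radial distribution of the Fourier energy of a second fractal measure.
\end{remark}

\subsection*{The pinned distance problem}
For $A\subset\R^2$ and $y\in\R^2$, let $\Delta_y(A)=\{|x-y|:x\in A\}$. Falconer's conjecture \cite{Fal} asserts that a compact set $A\subset\R^d$ with $\dim_HA>d/2$ determines a set of distances of positive measure. It was recently proved by OpenAI \cite{OAI}; see also \cite{BIY}. The pinned conjecture asks for more, namely a single point $y\in A$ with $|\Delta_y(A)|>0$, and it is not covered by that theorem.

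In the plane, the pinned statement was proved for $\dim_HA>3/2$ by Peres and Schlag \cite{PS}, for $\dim_HA>4/3$ by Liu \cite{Liu} using Wolff's estimate \cite{Wolff}, and for $\dim_HA>5/4$ in \cite{GIOW}. Liu \cite{LiuReg} reached the conjectured threshold $1$ when the Hausdorff and packing dimensions agree. Gan, Liu and Wu \cite{GLW} found another proof of the $5/4$ theorem and improved it for sets of packing dimension less than $2$. To our knowledge, $5/4$ has remained the best threshold for general sets. Theorem \ref{thm:main} lowers it.

\begin{theorem}\label{thm:pinned}
There is an absolute constant $c>0$ with the following property. If $A,A'\subset\R^2$ are compact sets of Hausdorff dimension greater than $\frac54-c$, then $|\Delta_y(A)|>0$ for some $y\in A'$. In particular, this applies to $A'=A$.
\end{theorem}

We have not computed $c$, and the value given by the proof is small. Theorem \ref{thm:pinned} does not settle the pinned conjecture.

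Let us describe the proof of Theorem \ref{thm:main}. We sort the points of the support of $\nu$ by their \emph{profile}, which records the mass of balls at every scale, as in \cite{KS,LiuReg,GLW}. For most profiles, a two-step argument in the spirit of \cite{DORZ,Kim} gains a power for every $r$. The remaining profiles are \emph{critical}: the measure is uniform down to scale $R^{-1/2}$, and each $R^{-1/2}$-square carries about $R^{1/4}$ points.

For a critical profile, the bound $R^{-3/4}$ can be attained only if the matrix $(e^{ir|y-y'|})$ between neighboring squares has nearly the largest possible norm. We call such a radius resonant. The main new observation is that many resonant radii force a large norm at many differences $r-r'$. These differences are much smaller than $R$, and at such frequencies the points are too numerous for a large norm to occur. Hence resonant radii are rare. The Cauchy--Schwarz step here is modeled on the Hal\'asz--Montgomery method \cite{Mont}, and the use of traces to control large values is borrowed from Guth and Maynard \cite{GM}. The passage from large squares to small ones is the $L^2$ ball inflation of \cite{GLW}.

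Section \ref{sec:example} contains the example for the parabola. Section \ref{sec:prelim} introduces profiles and collects weighted estimates. In Section \ref{sec:pinned} we deduce Theorem \ref{thm:pinned} from Theorem \ref{thm:main}. Section \ref{sec:resonant} bounds the set of resonant radii, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.

A $\rho$-square is a dyadic square of side comparable to $\rho$. We write $\om_\sigma$ for the center of an arc $\sigma$, $DU$ for the concentric dilate of a rectangle or strip $U$, and $N_\rho(Z)$ for the $\rho$-neighborhood of $Z$. Errors of size $O(R^{-100}\|f\|_2^2)$ coming from rapidly decaying tails are called negligible and are omitted.

\section{A sharp example for a single radius}\label{sec:example}
The only property of the pruning used in \cite{GIOW} is that the retained strips of width $R^{-1/2}$ have mass about $R^{-1/2}$. The following instance of the example in \cite{BBCRV} shows that this property and curvature alone cannot beat the exponent $-3/4$.

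\begin{prop}\label{prop:example}
There are a probability measure $\nu$ and a nonzero $f\in L^2([0,1])$ such that $\nu(B(y,\rho))\les\rho^{5/4}$, every strip of width $R^{-1/2}$ has mass $\les R^{-1/2}$, and
\[ \int\Big|\int_0^1e^{iR(y_1\xi+y_2\xi^2)}f(\xi)\,d\xi\Big|^2d\nu(y)\gtrsim R^{-3/4}\|f\|_2^2. \]
\end{prop}
\begin{proof}
Let $\nu$ be uniform on the $(100R)^{-1}$-neighborhood of $2\pi(R^{-3/4}\Z\times R^{-1/2}\Z)$ in $B(0,1/2)$. Let $f$ be the indicator function of the $(100R)^{-1}$-neighborhood of $R^{-1/4}\Z$ in $[0,1]$. The phase is within $1/10$ of $2\pi\Z$ on the two supports, so the inner integral has size $\sim R^{-3/4}\sim\|f\|_2^2$. A ball of radius $R^{-j}$, $0\le j\le1$, has mass $\les R^{-\min(2j,\,j+1/2,\,5/4)}$. This gives both mass bounds.
\end{proof}

The profile of this measure is critical in the sense of Section \ref{sec:resonant}.

\section{Profiles and weighted estimates}\label{sec:prelim}
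Let $\cF$ be the set of functions $F:[0,1]\to\R$ with
\[ F(0)=0,\qquad 0\le F(j')-F(j)\le2(j'-j)\ \text{ for }j\le j',\qquad F(j)\ge\tfrac54j. \]
It is compact in the uniform norm. For $F\in\cF$, put
\[ \Psi(j)=F(j)-\tfrac j2,\qquad G(j)=F(j)-j,\qquad G[p,b]=\min_{p\le j\le b}G(j). \]
Let $\nu$ be a probability measure on $B(0,1/2)$. A Borel set $Y\subset B(0,1/2)$ is \emph{$(F,\eta)$-regular} if
\[ R^{-F(j)-\eta}\le\nu(B(y,R^{-j}))\le R^{-F(j)+\eta}\qquad\text{for all }y\in Y,\ 0\le j\le1. \]
Fix such a set, with $\eta>0$ small. We write $X\less X'$ if $X\les R^{C\eta}X'$ for an absolute constant $C$. The constant implicit in $\les$ may depend on $F$ and $\eta$.

\begin{lemma}\label{lem:basic}
Let $0\le b\le j\le1$.
\begin{enumerate}[label=(\alph*)]
\item For any set $Z$, the number of $R^{-b}$-squares meeting $Y\cap Z$ is $\less R^{F(b)}\nu(N_{R^{-b}}(Z))$.
\item If $u\sim R^j$ and $y\in Y$, then
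\[ \int_{|y-y'|\les R^{-b}}(1+u|y-y'|)^{-\frac12}\,d\nu(y')\less u^{-\frac12}R^{-\min_{[b,j]}\Psi}. \]
Consequently, $\int_{P\cap Y}|E_uf|^2d\nu\less u^{-\frac12}R^{-\min_{[b,j]}\Psi}\|f\|_2^2$ for every $R^{-b}$-square $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), choose a point of $Y\cap Z$ in each square. The balls of radius $R^{-b}$ about these points have bounded overlap. For (b), decompose dyadically in $|y-y'|$. The last assertion follows from Schur's test, since the kernel of $E_uE_u^*$ is $O((1+u|y-y'|)^{-1/2})$.
\end{proof}

For $0\le p\le b\le1$, let $U_{p,b}(y,\om)$ be the rectangle centered at $y$ with length $R^{-p}$ in the direction $\om$ and width $R^{-b}$.

\begin{lemma}\label{lem:good}
Let $y\in Y$ and $D\ge1$. Partition $\S^1$ into arcs $\sigma$ of comparable lengths, all $\les R^{p-b}$. Then all but a fraction $O(R^{-\eta})$ of the arcs satisfy
\begin{equation}\label{eqn:good}
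\nu\big(DU_{p,b}(y,\om_\sigma)\big)\le D^3R^{4\eta}R^{-b-G[p,b]}.
\end{equation}
\end{lemma}
\begin{proof}
For $\om\in\sigma$ we have $DU_{p,b}(y,\om_\sigma)\subset CDU_{p,b}(y,\om)$. A point at distance $\rho$ from $y$ lies in the latter rectangle for a set of $\om$ of measure $\les\min(1,DR^{-b}/\rho)$, and only if $\rho\les DR^{-p}$. Summing over dyadic $\rho$ gives
\[ \int_{\S^1}\nu\big(CDU_{p,b}(y,\om)\big)\,d\om\les D^3R^{2\eta}R^{-b-G[p,b]}. \]
Now apply Chebyshev's inequality.
\end{proof}
When \eqref{eqn:good} holds, we say that $\sigma$ is \emph{good for} $(y,p,b,D)$.

We use two standard forms of the wave packet decomposition. The first is on the circle; see \cite[Section 3]{Guth}. Let $Q$ be a square of side $\rho\le1$, and suppose that $R^{1/4}\le L:=u\rho\le2R$. Then $f=\sum_Tf_T$, where the tubes $T$ have length $\rho$ and width $\rho L^{-1/2}$. Each $f_T$ is supported in an arc of length $O(L^{-1/2})$ which contains the direction of $T$ and meets the support of $f$. On $Q$, the function $E_uf_T$ is negligible outside $R^\eta T$. For every collection $\W$ of tubes,
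\begin{equation}\label{eqn:ortho}
\Big\|\sum_{T\in\W}f_T\Big\|_2^2\les\sum_{T\in\W}\|f_T\|_2^2\les\|f\|_2^2.
\end{equation}

The second form is in physical space. For each $\theta$, let $\T_\theta$ be a tiling of the plane by strips of width $R^{-1/2}$ parallel to $\om_\theta$. Fix a Schwartz function $\phi\ge0$ on $\R$ with $\hat\phi$ compactly supported and $\sum_n\phi(\cdot-n)=1$. To the $n$-th strip $T\in\T_\theta$ we attach $\phi_T(y)=\phi(R^{1/2}y\cdot\om_\theta^\perp-n)$. Fix also a Schwartz function $\phi_0$ on $\R^2$ with $\hat\phi_0$ compactly supported and $|\phi_0|\ge1$ on $B(0,10)$. For $r\in[R/2,2R]$, put
\[ v_T=\phi_0\,\phi_T\,E_r(\chi_\theta f),\qquad T\in\T_\theta. \]
Then $\hat{v_T}$ is supported in an $O(1)\times O(R^{1/2})$ rectangle about the arc $r\theta$, and $v_T$ is negligible outside $R^\eta T\cap B(0,R^\eta)$. By Bernstein's inequality and Plancherel's theorem,
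\begin{equation}\label{eqn:vT}
\|v_T\|_\infty^2\les R^{\frac12}\|v_T\|_2^2,\qquad\sum_T\|v_T\|_2^2\les R^{-1}\|f\|_2^2.
\end{equation}

\begin{theorem}[Weighted refined decoupling]\label{thm:dec}
Let $\W\subset\bigcup_\theta\T_\theta$. Let $0\le H\le R^{10}$, and suppose that $H(x)\sim H(x')$ whenever $|x-x'|\le R^{-1}$. Write $H(Z)=\int_ZH$. Then
\[ \int\Big|\sum_{T\in\W}v_T\Big|^2H\less\|H\|_\infty^{\frac13}\Big(R^{\frac12}\max_{T\in\W}H(R^{2\eta}T)\Big)^{\frac23}\sum_{T\in\W}\|v_T\|_2^2. \]
\end{theorem}
This is a known consequence of the refined decoupling theorem of \cite{GIOW}. When $H$ is the indicator function of a union of $R^{-1}$-squares, it is the case $d=m=2$ of \cite[Theorem 3.2]{Kim}, rescaled by $R$. The general case follows by applying this to the dyadic level sets of $H$.

\section{Application to the pinned distance problem}\label{sec:pinned}
We deduce Theorem \ref{thm:pinned} from Theorem \ref{thm:main}, following the scheme of \cite{Liu,GIOW}. Let $\pi_y(x)=(x-y)/|x-y|$. We need Orponen's radial projection theorem \cite{Orp}, in the form given in \cite[Theorem 3.7]{GIOW}.

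\begin{theorem}\label{thm:orponen}
Let $s>1$. Let $\mu,\nu$ be probability measures in the unit disc with disjoint supports, each giving mass $\les\rho^s$ to every ball of radius $\rho$. Then $\int\|\pi_y\mu\|_{L^q(\S^1)}^q\,d\nu(y)<\infty$ for some $q>1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:pinned}]
We may assume that $c_0<1/4$. Let $c=c_0/2$ and $s=5/4-c$. After rescaling, Frostman's lemma gives probability measures $\mu$ on $A$ and $\nu$ on $A'$ as in Theorem \ref{thm:orponen}, supported in $B(0,1/2)$. Let $d_0>0$ be the distance between their supports, and put $J=(d_0/2,2)$. Constants in this proof may depend on $\mu$ and $\nu$.

Let $R$ be a large dyadic number. Then $\nu$ satisfies \eqref{eqn:nu}. Write $f_r(\om)=\hat\mu(r\om)$. An interval $I\subset[R/2,2R]$ of length $1\le L\le R/10$ has a smooth radial majorant whose inverse Fourier transform is $O(RL(1+R|z|)^{-1/2}(1+L|z|)^{-10})$. Integrating this kernel against $\mu\times\mu$ gives
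\[ \int_I\|f_r\|_2^2\,r\,dr\les R^{\frac12}L^{\frac32-s}\le R^{2-s}(L/R)^{\frac14}. \]
Thus $d\la=C^{-1}R^{s-2}\|f_r\|_2^2\,r\,dr$, restricted to $[R/2,2R]$, satisfies \eqref{eqn:la}. Let $\beta$ be the pruning given by Theorem \ref{thm:main}.

Take a radial Littlewood--Paley decomposition with multipliers $\psi(|\xi|/R)$, where $\psi$ is supported in $[1/2,2]$, and let $\mu_R$ be the corresponding piece of $\mu$. The integral of $\mu_R$ over the circle of radius $t$ about $y$ is a constant multiple of $tM_{R,y}(t)$, where
\[ M_{R,y}(t)=\int_0^\infty J_0(rt)\psi(r/R)E_rf_r(y)\,r\,dr \]
and $J_0$ is the Bessel function. As a distribution on $J$, the pushforward of $\mu$ under $x\mapsto|x-y|$ is the sum of these circular integrals and a smooth function. It therefore suffices to prove that
\begin{equation}\label{eqn:sum}
\int\|M_{R,y}\|_{L^1(J)}\,d\nu(y)\les R^{-c'}\qquad\text{for some }c'>0.
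\end{equation}
Indeed, the pushforward is then absolutely continuous for $\nu$-almost every $y$, and it is a probability measure on $\Delta_y(A)$.

Define $M^\beta_{R,y}$ by replacing $E_r$ with $E_r^\beta$. The Hankel transform is an isometry of $L^2(r\,dr)$, so
\[ \int\|M^\beta_{R,y}\|_{L^2(J)}^2\,d\nu(y)\les\int_{R/2}^{2R}\cN_r(\beta,\nu)\|f_r\|_2^2\,r\,dr\les R^{2-s-\frac34-c_0}=R^{-c}. \]

The remaining part is $\sum_\theta(1-\beta(y,\theta))\int k_\theta(y-x,t)\,d\mu(x)$, where
\[ k_\theta(z,t)=\int_{\R^2}e^{iz\cdot\xi}J_0(t|\xi|)\psi(|\xi|/R)\chi_\theta(\xi/|\xi|)\,d\xi. \]
For $t\in J$, the factor $J_0(t|\xi|)$ is a sum of two terms $e^{\pm it|\xi|}$ multiplied by symbols of order $-1/2$. The integral is over an $R\times R^{1/2}$ box, on which $|\xi|-\xi\cdot\om_\theta$ is bounded and smooth at the scale of the box. Integration by parts gives
\[ |k_\theta(z,t)|\les R\sum_\pm(1+R|z\cdot\om_\theta\pm t|)^{-2}(1+R^{\frac12}|z\cdot\om_\theta^\perp|)^{-2}. \]
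Since $|x-y|\ge d_0$, it follows that
\[ \|M_{R,y}-M^\beta_{R,y}\|_{L^1(J)}\les\int_{\S^1}h_y\,d(\pi_y\mu),\qquad
h_y(e)=\sum_\theta\frac{1-\beta(y,\theta)}{(1+R^{1/2}|e\cdot\om_\theta^\perp|)^2}. \]
We have $h_y\les1$, and $\iint h_y(e)\,de\,d\nu(y)\les R^{-c_0}$ by \eqref{eqn:main}. By H\"older's inequality and Theorem \ref{thm:orponen}, the remaining part contributes $O(R^{-c_0(1-1/q)})$ to \eqref{eqn:sum}. This completes the proof.
\end{proof}

\section{Resonant radii}\label{sec:resonant}
We call $F\in\cF$ \emph{critical} if $\Psi(j)>\Psi(1)$ for all $1/2<j<1$. In this section $F$ is critical and $Y$ is $(F,\eta)$-regular. By continuity, $1\ge F(1/2)\ge F(1)-1/4\ge1$. Hence
\begin{equation}\label{eqn:critical}
F(j)=2j\ \text{ on }[0,\tfrac12],\qquad\Psi(\tfrac12)=\Psi(1)=\tfrac34,\qquad\Psi>\tfrac34\ \text{ on }(\tfrac12,1).
\end{equation}

We first choose the parameters. Let $b$ minimize $\Psi$ over $[\frac12+\epsilon,\frac{31}{32}]$. If $\epsilon$ is small enough, then \eqref{eqn:critical} gives
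\begin{equation}\label{eqn:b}
b=\tfrac12+k,\qquad 0<k\le\tfrac1{200},\qquad\Psi(b)=\min_{[b,31/32]}\Psi.
\end{equation}
Since $G(j)=\Psi(j)-j/2$, it also gives
\[ G[\tfrac12,b]=\tfrac12-\tfrac k2+\delta\qquad\text{for some }0<\delta\le\tfrac k2. \]
We take $\zeta>0$ small compared with $\delta$, and then $\eta$ small compared with $\zeta$. Put
\[ a=\tfrac12-\zeta,\qquad D=R^{3\zeta}. \]
The constants in $O(\zeta)$ below are absolute.

Partition $\S^1$ into arcs $\tau$ of length $\sim R^{-k}$, each a union of arcs $\theta$. In each $R^{-b}$-square $P$ meeting $Y$, fix $y_P\in P\cap Y$. Let $\cG(P)$ be the set of $\tau$ which are good for $(y_P,\frac12,b,D)$, and let $Y_\tau$ be the union of the sets $P\cap Y$ with $\tau\in\cG(P)$. By \eqref{eqn:good},
\begin{equation}\label{eqn:strip}
\nu\big(DU_{1/2,b}(y_P,\om_\tau)\big)\les R^{-1-\frac k2-\delta+O(\zeta)}\qquad\text{for }\tau\in\cG(P).
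\end{equation}

We consider only those $\tau$ which lie in a fixed arc of length $1/10$, with center $\om_0$. Let $\chi_\tau$ be a bump function adapted to $3\tau$ and equal to $1$ on $2\tau$. For $\mathbf f=(f_\tau)$, define
\[ \cE_u\mathbf f=\sum_\tau1_{Y_\tau}E_u(\chi_\tau f_\tau),\qquad\|\mathbf f\|^2=\sum_\tau\|f_\tau\|_2^2. \]
Fix an $R^{-a}$-square $Q$ and let $\nu_Q=\nu|_{Q\cap Y}$.

\begin{prop}\label{prop:local}
Let $\la$ satisfy \eqref{eqn:la}.
\begin{enumerate}[label=(\alph*)]
\item For every $\tau$ and every $r\in[R/2,2R]$,
\[ \int_{Y_\tau}|E_r(\chi_\tau f)|^2\,d\nu_Q\less R^{-\frac54}\|f\|_2^2. \]
\item There is a set $\cR_Q$ with $\la(\cR_Q)\les R^{-1/50}$ such that, for $r\in[R/2,2R]\setminus\cR_Q$,
\[ \int|\cE_r\mathbf f|^2\,d\nu_Q\less R^{-\frac54}\|\mathbf f\|^2. \]
\end{enumerate}
\end{prop}
It is important that these bounds lose no power of $R^\zeta$. Part (b) rests on a gain at lower frequencies.

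\begin{lemma}\label{lem:low}
If $R^{3/4}\le u\le R^{31/32}$, then
\[ \int|\cE_u\mathbf f|^2\,d\nu_Q\les u^{-\frac12}R^{-\frac34-\delta+O(\zeta)}\|\mathbf f\|^2. \]
\end{lemma}
\begin{proof}
Decompose each $\chi_\tau f_\tau$ into wave packets $f_{\tau,T}$ on $Q$. The tubes have width at most $O(R^{-5/8+\zeta})$, which is less than $R^{-b}$, and their directions lie in $4\tau$. By Lemma \ref{lem:basic}(b), \eqref{eqn:b} and \eqref{eqn:ortho}, each $R^{-b}$-square $P\subset Q$ satisfies
\[ \int_P|\cE_u\mathbf f|^2\,d\nu_Q\less u^{-\frac12}R^{-\Psi(b)}\sum_{\tau\in\cG(P)}\ \sum_{T:\,R^\eta T\cap P\ne\emptyset}\|f_{\tau,T}\|_2^2. \]
Fix $\tau$ and $T$, and suppose that $f_{\tau,T}$ occurs in this sum for some $P_0$. Every $P$ for which it occurs lies, with its $R^{-b}$-neighborhood, in $DU_{1/2,b}(y_{P_0},\om_\tau)$. By Lemma \ref{lem:basic}(a) and \eqref{eqn:strip}, there are $\les R^{F(b)-1-k/2-\delta+O(\zeta)}$ such squares. Sum over $P$, and use $F(b)-\Psi(b)=\frac14+\frac k2$.
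\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Throughout the proof, $z=y-y'$.

For (a), we apply Schur's test on $L^2(\nu_Q|_{Y_\tau})$ to the kernel $\int\chi_\tau^2e^{irz\cdot\om}d\om$. By van der Corput's lemma, this kernel is $O((1+r|z|)^{-1/2})$. The region $|z|\le R^{-1/2}$ contributes $\less R^{-5/4}$, by Lemma \ref{lem:basic}(b) and \eqref{eqn:critical}. For $|z|>R^{-1/2}$, the kernel is negligible unless $z/|z|\in\pm4\tau$. In that case $y'\in DU_{1/2,b}(y_P,\om_\tau)$, where $P\ni y$. By \eqref{eqn:strip}, this region contributes $\les R^{-5/4-k/2+O(\zeta)}\le R^{-5/4}$.

We prove (b) in three steps. All operator norms are taken on $L^2(\nu_Q)$.

\smallskip
\emph{Step 1: the kernel.} The operator $K_u=\cE_u\cE_u^*$ has kernel
\[ K_u(y,y')=\sum_\tau1_{Y_\tau}(y)1_{Y_\tau}(y')\int\chi_\tau(\om)^2e^{iuz\cdot\om}\,d\om. \]
On $Q-Q$, take a smooth partition of unity
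\[ 1=\kappa_0(z)+\sum_\rho\big(\kappa_\rho(z)+\kappa_\rho(-z)\big), \]
where $\rho$ is dyadic and $R^{-b}\les\rho\les R^{-a}$. Here $\kappa_0$ is adapted to $|z|\les R^{-b}$. The function $\kappa_\rho\ge0$ is adapted to $|z|\sim\rho$ and vanishes when $z/|z|$ is within $1/2$ of $-\om_0$. All these cutoffs have Fourier transforms with $L^1$ norm $O(1)$. Multiplying a kernel by one of them therefore increases its operator norm by at most a constant factor. Also, $\kappa_\rho(-z)K_u$ is the adjoint of $\kappa_\rho(z)K_u$.

The kernel $\kappa_0K_r$ connects each $R^{-b}$-square $P$ to only $O(1)$ others. On $P$ we have $\cE_r\mathbf f=E_r(\sum_{\tau\in\cG(P)}\chi_\tau f_\tau)$. So Lemma \ref{lem:basic}(b) gives
\begin{equation}\label{eqn:near}
\|\kappa_0K_r\|\less R^{-\frac54},\qquad r\in[R/2,2R].
\end{equation}

For real $u$, let $S_{\rho,u}$ be the operator with kernel $w_\rho(y,y')e^{iu|y-y'|}$, where
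\[ w_\rho(y,y')=\kappa_\rho(z)|z|^{-\frac12}\sum_\tau1_{Y_\tau}(y)1_{Y_\tau}(y')\chi_\tau(z/|z|)^2. \]
Note that $0\le w_\rho\les\rho^{-1/2}$ and that $w_\rho$ does not depend on $u$. For $\rho=R^{-j}$, Schur's test gives
\begin{equation}\label{eqn:schur}
\|S_{\rho,u}\|\less R^{-\Psi(j)}.
\end{equation}
By \eqref{eqn:critical}, $\Psi(j)\ge3/4$ for $j\ge1/2$, and $\Psi(j)\ge3/4-2\zeta$ for $j\ge a$.

Let $u\ge R^{3/4}$ and apply stationary phase \cite[Theorem 7.7.5]{Hor} to each $\tau$. For an absolute constant $c_1\ne0$, the kernels of $\kappa_\rho K_u$ and $c_1u^{-1/2}S_{\rho,u}$ differ by $O(R^{3k}(u\rho)^{-1})$. Since $u\rho\gtrsim R^{1/4-k}$, this is $O(R^{-1/10}(u\rho)^{-1/2})$. Schur's test now gives
\begin{equation}\label{eqn:stat}
\big\|\kappa_\rho K_u-c_1u^{-\frac12}S_{\rho,u}\big\|\les u^{-\frac12}R^{-\frac34-\frac1{20}}.
\end{equation}
Together with Lemma \ref{lem:low}, this yields
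\begin{equation}\label{eqn:lowS}
\|S_{\rho,u}\|\les R^{-\frac34-\delta+O(\zeta)}\qquad\text{for }R^{\frac34}\le u\le R^{\frac{31}{32}}.
\end{equation}

\smallskip
\emph{Step 2: the resonant set.} Let $\cR_Q$ be the set of $r\in[R/2,2R]$ such that
\begin{equation}\label{eqn:res}
\|S_{\rho,r}\|\ge R^{-\frac34-\frac\delta8}
\end{equation}
for some $\rho\ge R^{-1/2}$. Suppose that $r\notin\cR_Q$. Then $\|S_{\rho,r}\|\less R^{-3/4}$ for every $\rho$, where we use \eqref{eqn:schur} for $\rho<R^{-1/2}$. By \eqref{eqn:near} and \eqref{eqn:stat}, $\|K_r\|\less R^{-5/4}$. This is the estimate in (b).

\smallskip
\emph{Step 3: differences of resonant radii.} It remains to bound $\la(\cR_Q)$. Fix $\rho\ge R^{-1/2}$ and drop it from the notation. Since $w\les R^{1/4}$ and $\nu_Q(Q)\less R^{-2a}$, the Hilbert--Schmidt norm satisfies $\|S_u\|_{HS}\les R^{-3/4+O(\zeta)}$ for all $u$. Consider
\[ t(u)=\operatorname{tr}\big((S_uS_u^*)^2\big)=\int We^{iu\Phi}\,d\nu_Q^{\otimes4}, \]
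where
\begin{align*}
W&=w(y_1,y_2)\,w(y_3,y_2)\,w(y_3,y_4)\,w(y_1,y_4)\ge0,\\
\Phi&=|y_1-y_2|-|y_3-y_2|+|y_3-y_4|-|y_1-y_4|.
\end{align*}
The function $t$ is real and even, and $\|S_u\|^4\le t(u)\le\|S_u\|^2\|S_u\|_{HS}^2$. Hence $t(0)\les R^{-3+O(\zeta)}$. By \eqref{eqn:lowS},
\[ t(u)\les R^{-3-2\delta+O(\zeta)}\qquad\text{for }R^{\frac34}\le|u|\le R^{\frac{31}{32}}. \]

Let $r_1,\dots,r_n$ be $R^{3/4}$-separated radii which satisfy \eqref{eqn:res} and lie in an interval of length $R^{31/32}$. The Cauchy--Schwarz inequality for the positive measure $W\,d\nu_Q^{\otimes4}$ gives
\[ n^2R^{-6-\delta}\le\Big(\sum_it(r_i)\Big)^2\le t(0)\sum_{i,i'}t(r_i-r_{i'})\les R^{-6+O(\zeta)}\big(n+n^2R^{-2\delta}\big). \]
Since $\zeta$ is small compared with $\delta$, the last term can be absorbed. Thus $n\les R^{\delta+O(\zeta)}$.

There are $O(R^{1/32})$ intervals to consider and $O(\log R)$ values of $\rho$. So $\cR_Q$ is covered by $\les R^{1/32+\delta+O(\zeta)}$ intervals of length $2R^{3/4}$. By \eqref{eqn:la}, each has $\la$-measure $O(R^{-1/16})$. Since $\delta\le1/400$, we obtain $\la(\cR_Q)\les R^{-1/50}$.
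\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We prove the theorem one profile at a time.

\begin{prop}\label{prop:profile}
For each $F\in\cF$ there is $\eta=\eta(F)>0$ such that the following holds when $R$ is large depending on $F$. If $Y$ is $(F,\eta)$-regular and $\la$ satisfies \eqref{eqn:la}, then there is a pruning $\beta$ with
\[ \sum_\theta(1-\beta(y,\theta))\les R^{\frac12-\eta}\quad\text{for }y\in Y,\qquad\int\cN_r(\beta,\nu|_Y)\,d\la(r)\le R^{-\frac34-\eta}. \]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:profile}]
By compactness, there are $F_1,\dots,F_n\in\cF$ such that every $F\in\cF$ is within $\eta(F_i)/2$ of some $F_i$. Let $\gamma=\frac14\min_i\eta(F_i)$ and $c_0=\gamma/2$. For $y$ in the support of $\nu$, define $F_y$ by $\nu(B(y,R^{-j}))=R^{-F_y(j)}$. This function is nondecreasing, $F_y(0)=0$, and $F_y(j)\ge5j/4-c_0$.

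For dyadic $\rho'<\rho$, the set of $y$ with $\nu(B(y,\rho'))<R^{-\gamma}(\rho'/\rho)^2\nu(B(y,\rho))$ has measure $O(R^{-\gamma})$. To see this, cover it by a grid of squares of side $\rho'/2$ and sum. So, outside a set of measure $O(R^{-\gamma}\log^2R)$,
\[ F_y(j')-F_y(j)\le2(j'-j)+2\gamma\qquad\text{for all }0\le j\le j'\le1. \]
For such $y$, the function
\[ j\mapsto\max\Big(\tfrac54j,\ \inf_{0\le l\le j}\big(F_y(l)+2(j-l)\big)\Big) \]
belongs to $\cF$ and is within $2\gamma$ of $F_y$. We can therefore partition these points into $(F_i,\eta(F_i))$-regular sets $Y_i$, $1\le i\le n$. On $Y_i$ use the pruning given by Proposition \ref{prop:profile}, and put $\beta=0$ elsewhere. Summing over $i$ gives \eqref{eqn:main} for large $R$.
\end{proof}

To prove Proposition \ref{prop:profile}, it suffices to bound the integral by $\less R^{-3/4-\delta'}$, with $\delta'>0$ independent of $\eta$. We then take $\eta$ sufficiently small.

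\subsection{Critical profiles}
We use the notation of Section \ref{sec:resonant}. For $\theta\subset\tau$, put $\beta(y,\theta)=1_{Y_\tau}(y)$. By Lemma \ref{lem:good}, this pruning discards a fraction $O(R^{-\eta})$ of the arcs at each point of $Y$. We have
\[ E_r^\beta f=\sum_\tau1_{Y_\tau}E_rf_\tau,\qquad f_\tau=\sum_{\theta\subset\tau}\chi_\theta f. \]
After splitting the sum into $O(1)$ parts, we may assume that all $\tau$ lie in an arc of length $1/10$.

Fix $r$ and normalize $\|f\|_2=1$. Decompose each $f_\tau$ into wave packets $f_{\tau,T}$ on a unit square containing $Y$. For each $R^{-a}$-square $Q$, let
\[ f_\tau^Q=\sum_{T:\,R^\eta T\cap Q\ne\emptyset}f_{\tau,T},\qquad e_{Q,\tau}=\sum_{T:\,R^\eta T\cap Q\ne\emptyset}\|f_{\tau,T}\|_2^2. \]
Then $f_\tau^Q$ is supported in $2\tau$ and $\|f_\tau^Q\|_2^2\les e_{Q,\tau}$. On $Q$, the function $E_r^\beta f$ agrees with $\cE_r((f_\tau^Q)_\tau)$ up to a negligible error. Each $R^\eta T$ meets $O(R^a)$ squares $Q$ in the unit ball. Two such tubes at angle $\gtrsim R^{-k}$ meet $O(R^k)$ common squares. Hence
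\begin{equation}\label{eqn:kakeya}
\sum_Q\sum_\tau e_{Q,\tau}\les R^a,\qquad\sum_Qe_{Q,\tau}e_{Q,\tau'}\les R^k\|f_\tau\|_2^2\|f_{\tau'}\|_2^2,
\end{equation}
where the second bound holds when $\tau$ and $\tau'$ are separated by at least $10$ other arcs.

Let $\cQ_r$ be the set of $Q$ with $r\in\cR_Q$. For $Q\notin\cQ_r$ we use Proposition \ref{prop:local}(b). For $Q\in\cQ_r$ we use part (a) and the triangle inequality. In both cases,
\[ \int|E_r^\beta f|^2\,d\nu_Q\less R^{-\frac54}\Big(\sum_\tau e_{Q,\tau}+1_{Q\in\cQ_r}\sum_{\tau,\tau'\text{ separated}}(e_{Q,\tau}e_{Q,\tau'})^{\frac12}\Big). \]
Sum over $Q$ using Cauchy--Schwarz and \eqref{eqn:kakeya}. Since $(\sum_\tau\|f_\tau\|_2)^2\les R^k$, we get
\[ \cN_r(\beta,\nu|_Y)\less R^{-\frac54}\big(R^a+R^{\frac{3k}2}(\#\cQ_r)^{\frac12}\big). \]
There are $O(R^{2a})$ squares $Q$, so $\int\#\cQ_r\,d\la\les R^{2a-1/50}$. The measure $\la$ has bounded mass, and $3k/2<1/100$. Therefore
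\[ \int\cN_r(\beta,\nu|_Y)\,d\la(r)\less R^{-\frac54+a}=R^{-\frac34-\zeta}. \]
This proves Proposition \ref{prop:profile} for critical profiles.

\subsection{Noncritical profiles}
Here we obtain a gain for every $r\in[R/2,2R]$. The letters $b$ and $D$ are chosen anew.

\subsubsection{Choice of scales}
Since $F$ is not critical, there is $b$ such that
\begin{equation}\label{eqn:admissible}
\tfrac12<b<1,\qquad\Psi(b)=\min_{[b,1]}\Psi.
\end{equation}
Let $p=2b-1>0$. Suppose that $p>1/2$ and $F(p)=5p/4$. Then $\Psi(p)=3p/4\le\Psi(j)$ for all $j\ge p$, so $p$ also satisfies \eqref{eqn:admissible}, and we replace $b$ by $p$. Each replacement doubles $1-b$, so this process stops. Recalling that $G(j)\ge j/4$, we are left with two cases:
\begin{enumerate}[label=(\Alph*)]
\item $G[p,b]>p/4$;
\item $p\le1/2$ and $G[p,b]=G(p)=p/4$.
\end{enumerate}

\subsubsection{The pruning}
Let $D=R^{10\eta}$. Call $T\in\T_\theta$ \emph{good} if $R^\eta T$ contains a point $y\in Y$ such that $\theta$ is good for both $(y,0,\frac12,D)$ and $(y,0,\min(p,\frac12),D)$. Since $G[0,j]=0$ for all $j$, every good strip satisfies
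\begin{equation}\label{eqn:goodT}
\nu(R^{5\eta}T)\less R^{-\frac12},\qquad\nu\big(N_{R^{-p+5\eta}}(T)\big)\less R^{-p}\quad\text{if }p\le\tfrac12.
\end{equation}

Partition $\S^1$ into arcs $\sigma$ of length $\sim R^{b-1}=R^{p-b}$, each a union of arcs $\theta$. In each $R^{-b}$-square $P$ meeting $Y$, fix $y_P\in P\cap Y$. Let $\cG(P)$ be the set of $\sigma$ which are good for $(y_P,p,b,D)$. For $y\in P\cap Y$ and $\theta\subset\sigma$, put
\[ \beta(y,\theta)=1_{\sigma\in\cG(P)}\sum_{T\in\T_\theta\text{ good}}\phi_T(y). \]
If $\theta$ passes both tests at $y$, then every $T\in\T_\theta$ with $y\in R^\eta T$ is good, and the sum is $1-O(R^{-10})$. So Lemma \ref{lem:good} gives $\sum_\theta(1-\beta(y,\theta))\les R^{1/2-\eta}$ on $Y$.

\subsubsection{The estimate on small squares}
Let $v_\theta$ be the sum of $v_T$ over the good $T\in\T_\theta$. Put $v_\sigma=\sum_{\theta\subset\sigma}v_\theta$ and $v_P=\sum_{\sigma\in\cG(P)}v_\sigma$. Then $|E_r^\beta f|\le|v_P|$ on $P\cap Y$.

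Let $\phi_P(x)=\phi_0(R^b(x-y_P))$. The Fourier transform of $\phi_Pv_P$ is supported within $O(R^b)$ of the circle of radius $r$. A smooth radial cutoff to this annulus has kernel $O(R^{1+b}(1+R|z|)^{-1/2})$. By the $TT^*$ argument, Lemma \ref{lem:basic}(b) and \eqref{eqn:admissible},
\[ \int_{P\cap Y}|v_P|^2\,d\nu\less R^{\frac12+b-\Psi(b)}\|\phi_Pv_P\|_2^2\les R^{\frac{1-b}2}R^{2b-F(b)}\sum_{\sigma\in\cG(P)}\|\phi_Pv_\sigma\|_2^2. \]
In the last step we used that the functions $\phi_Pv_\sigma$ have boundedly overlapping Fourier supports.

The Fourier transform of $v_\sigma$ is supported in an $O(R^p)\times O(R^b)$ rectangle. Hence $|v_\sigma|^2\les|v_\sigma|^2*(R^{p+b}w_\sigma)$, where
\[ w_\sigma(x)=\big(1+R^p|x\cdot\om_\sigma|+R^b|x\cdot\om_\sigma^\perp|\big)^{-1000/\eta}. \]
Summing over $P$, we arrive at
\begin{equation}\label{eqn:twostep}
\int_Y|E_r^\beta f|^2\,d\nu\less R^{\frac{1-b}2}\sum_\sigma\int|v_\sigma|^2H_\sigma,
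\end{equation}
where
\[ H_\sigma(x)=R^{p+b-F(b)}\sum_{P:\,\sigma\in\cG(P)}w_\sigma(x-y_P). \]

At a point $x$, only the squares $P$ with $x\in R^\eta U_{p,b}(y_P,\om_\sigma)$ contribute to $H_\sigma(x)$, up to a negligible error. If $P_0$ is one of them, all of them lie in $R^{2\eta}U_{p,b}(y_{P_0},\om_\sigma)$. So Lemma \ref{lem:basic}(a) and \eqref{eqn:good} give
\begin{equation}\label{eqn:Hsup}
\|H_\sigma\|_\infty\less R^{p-G[p,b]}.
\end{equation}
For $\theta\subset\sigma$, the rectangle $U_{p,b}(y_P,\om_\sigma)$ has width $O(R^{-b})\les R^{-1/2}$ in the direction $\om_\theta^\perp$. Each term of $H_\sigma$ has integral $O(R^{-F(b)})$. So, for good $T\in\T_\theta$, Lemma \ref{lem:basic}(a) and \eqref{eqn:goodT} give
\begin{equation}\label{eqn:Htube}
H_\sigma(R^{2\eta}T)\less\nu(R^{5\eta}T)\less R^{-\frac12}.
\end{equation}

\subsubsection{Conclusion in case (A)}
Apply Theorem \ref{thm:dec} to each term of \eqref{eqn:twostep}, using \eqref{eqn:Hsup}, \eqref{eqn:Htube} and \eqref{eqn:vT}. Since $(1-b)/2=(1-p)/4$, we obtain
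\[ \cN_r(\beta,\nu|_Y)\less R^{-1+\frac{1-p}4+\frac13(p-G[p,b])}=R^{-\frac34-\frac13(G[p,b]-\frac p4)}. \]
This is a power gain.

\subsubsection{Conclusion in case (B)}
Now \eqref{eqn:Hsup} reads $H_\sigma\less R^{2p-F(p)}$, and $H_\sigma$ is negligible outside the $R^{-p+\eta}$-neighborhood of $Y$. Let $Q$ range over the $R^{-p}$-squares meeting this neighborhood. Let $\phi_Q(x)=\phi_0(R^p(x-x_Q))$, where $x_Q$ is the center of $Q$. Up to a negligible error,
\[ H_\sigma\less H:=R^{2p-F(p)}\sum_Q|\phi_Q|^2. \]
Since $p\le1/2$, the functions $\phi_Qv_\theta$ have boundedly overlapping Fourier supports as $\theta$ varies. For fixed $\theta$, the strips $R^\eta T$ have overlap $\less1$. Thus
\[ \sum_\sigma\int|v_\sigma|^2H_\sigma\less\sum_\theta\int|v_\theta|^2H\less\sum_{T\text{ good}}\|v_T\|_\infty^2\,H(R^\eta T). \]
By Lemma \ref{lem:basic}(a) and \eqref{eqn:goodT}, the number of squares $Q$ within distance $R^{-p+2\eta}$ of a good $T$ is $\less R^{F(p)-p}$. Each contributes $\less R^{2p-F(p)}R^{-p-1/2}$ to $H(R^\eta T)$. Hence $H(R^\eta T)\less R^{-1/2}$. By \eqref{eqn:vT} and \eqref{eqn:twostep},
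\[ \cN_r(\beta,\nu|_Y)\less R^{-1+\frac{1-b}2}=R^{-\frac34-\frac p4}. \]
Since $p>0$, this is again a power gain. In both cases, integrating against $\la$ completes the proof of Proposition \ref{prop:profile}, and with it the proof of Theorem \ref{thm:main}.

\end{document}
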